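\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mf g}
\newcommand{\m}{\mf m}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathcal N}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{stand}{Standing Assumption}

\begin{document}
\title[Orthogonal and symplectic Gelfand--Tsetlin modules]
{Gelfand--Tsetlin modules over the orthogonal and symplectic Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

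\begin{abstract}
Let $\Ga$ be the Gelfand--Tsetlin subalgebra of the enveloping algebra $U$
of $\mf{so}(n)$ or $\mf{sp}(2n)$, defined in the second case by a chain
that passes through the symplectic oscillator algebras. We show that $U$
is free over $\Ga$, and that each character of $\Ga$ occurs in a nonzero,
uniformly bounded number of simple Gelfand--Tsetlin modules.

For all characters in the orthogonal case, and for nondegenerate ones in
the symplectic case, we find all weight multiplicities of the universal
modules and prove that each block has finitely many simple objects.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper concerns the Gelfand--Tsetlin modules of the complex Lie
algebras $\mf{so}(n)$ and $\mf{sp}(2n)$. These are the modules on which
the commutative algebra $\Ga$, generated by the centers of the enveloping
algebras along a chain of subalgebras, acts locally finitely.

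For $\mf{gl}(n)$, three finiteness theorems underlie the subject. The
enveloping algebra is free over $\Ga$ \cite{Ov,FO1}. Each character of
$\Ga$ occurs in finitely many simple modules, with an explicit bound on
multiplicities \cite{FO2}. Each block has finitely many simple objects
\cite{KTWWY,We}. The last two use realizations as a Galois order or as a
Coulomb branch (cf. also \cite{Ha}). For $\mf{so}(n)$, generic modules were
constructed in \cite{Ma,Di}, a single step of the chain was treated in
\cite{Kn}, and the classical integrable system was studied in
\cite{CE1,CE2}. To our knowledge, the finiteness problem for arbitrary
characters has remained open for $\mf{so}(n)$, and also for
$\mf{sp}(2n)$. We solve it here; the full statement is Theorem \ref{main}.

Part of the method has a parallel in Khare's work \cite{Kh} on deformations of the
symplectic oscillator algebra. There, a Verma module of generic weight is
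a multiplicity-free ladder of $\mf{sl}_2$-modules. Going down the ladder
and back multiplies by a polynomial in the weight, and this leads to finite
blocks. We construct such a ladder with one direction for each entry of a
Gelfand--Tsetlin pattern below the top row, and specialize it to arbitrary
characters. The oscillator algebra itself supplies the missing members of
the symplectic chain.

The first part is axiomatic. From four assumptions on a commutative
subalgebra, we deduce freeness, finite length, a multiplicity formula, and
finiteness of blocks. The second part checks the assumptions for the two
chains. It uses no formulas for the action on Gelfand--Tsetlin bases.

\section*{\bf Part 1 : General theory}

\section{Freeness and the universal modules}

\noindent{\bf Setup :}
\begin{enumerate}
\item $\g$ is a complex semisimple Lie algebra, and $U=U(\g)$ has its PBW
filtration. The symbol of $u$ is $\bar u\in S(\g)$.
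\item $\B$ is the flag variety, $N=\dim\B$, and $\Phi:T^*\B\to\g^*$ is the
moment map.
\item $\Ga\subset U$ is generated by commuting elements
$\ga_1,\dots,\ga_d$ of positive degree, where $d=\dim\g-N$. Among them are
generators of the center of $U$ whose symbols generate $S(\g)^\g$.
\item $\bar\Ga=\C[\bar\ga_1,\dots,\bar\ga_d]$, and $\N\subset\g^*$ is the
common zero set of the $\bar\ga_i$.
\end{enumerate}

\noindent{\bf Definitions :}
A $U$-module $V$ is a {\it Gelfand--Tsetlin module} if $\Ga$ acts on it
locally finitely. Then $V=\bigoplus V(\m)$, where $\m$ runs over the
maximal ideals of $\Ga$ and $V(\m)$ is the generalized eigenspace. We say
that $\m$ {\it occurs} in $V$ if $V(\m)\ne0$. The {\it universal module}
is $Z(\m)=U/U\m$.

\begin{stand}\label{A1}
$\dim\Phi^{-1}(\N)\le N$.
\end{stand}

\begin{theorem}\label{Tfree}\hfill
\begin{enumerate}
\item $\Ga$ is a polynomial algebra in the $\ga_i$, and $\gr\Ga=\bar\Ga$.
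As a right (or left) $\Ga$-module, $U$ has a basis containing $1$ whose
symbols form a basis of $S(\g)$ over $\bar\Ga$.
\item There is a constant $c$ such that every $Z(\m)$ is nonzero and has
length at most $c$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The set $\N$ lies in the nilpotent cone, which is the image of $\Phi$.
So $\dim\N\le\dim\g-d$, and the $\bar\ga_i$ form a homogeneous regular
sequence. They are therefore algebraically independent, and $S(\g)$ has a
homogeneous basis over $\bar\Ga$ containing $1$. Any lift of it is a basis
of $U$, by induction on degree (cf. \cite{FO1}).

(2) By (1), $Z(\m)\ne0$. It has a central character. Let $\mathcal D$ be
the sheaf of twisted differential operators on $\B$ attached to a dominant
weight with this central character. By \cite{BB}, the global sections
functor is exact, sends simple $\mathcal D$-modules to simple modules or to
zero, and sends $\mathcal M=\mathcal D\otimes_UZ(\m)$ to $Z(\m)$. So it is
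enough to bound the length of $\mathcal M=\mathcal D/\mathcal D\m$.

Now $\gr\mathcal M$ is a quotient of the structure sheaf of the subscheme
of $T^*\B$ defined by the $\bar\ga_i$. This subscheme has dimension at most
$N$ and does not depend on $\m$. Hence $\mathcal M$ is holonomic, and its
length is at most the sum $c$ of the multiplicities of the $N$-dimensional
components of the subscheme.
\end{proof}

\begin{stand}\label{A2}
For each $u\in U$ and each $i$, there are $a_j\in\Ga$, not all zero, with
$\sum_j\ga_i^jua_j=0$. The same holds with left and right exchanged.
\end{stand}

\begin{theorem}\label{Tfibre}\hfill
\begin{enumerate}
\item Each $\Ga u\Ga$ is finitely generated as a left and as a right
$\Ga$-module. (Thus $\Ga$ is a Harish-Chandra subalgebra in the sense of
\cite{DFO}.)
\item Each $Z(\m)$ is a Gelfand--Tsetlin module, and finitely generated
Gelfand--Tsetlin modules have finite length.
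\item Each $\m$ occurs in at least one, and at most $c$, isomorphism
classes of simple Gelfand--Tsetlin modules.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Left multiplications by the $\ga_i$ are commuting linear operators on
$U\otimes_\Ga\Frac\Ga$, each algebraic on $u$. So $\Ga u\Ga$ has finite
rank as a right module. A submodule of finite rank in a free module
involves only finitely many basis vectors, so it is finitely generated.
The other side is symmetric.

(2) By (1), $\Ga u\Ga/\Ga u\m$ is finite-dimensional, which gives the first
claim. A module generated by a finite-dimensional $\Ga$-submodule has a
finite filtration by quotients of universal modules.

(3) A simple Gelfand--Tsetlin module in which $\m$ occurs contains a nonzero
vector killed by $\m$, so it is a quotient of $Z(\m)$. Conversely, $\m$
occurs in every nonzero quotient of $Z(\m)$.
\end{proof}

\section{The centralizer of $\Ga$}

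Set $F=\C(\g^*)$ and $K=\Frac\bar\Ga$.

\begin{stand}\label{A3}
The extension $F/K$ is regular, i.e. the generic fibre of
$\g^*\to\Spec\bar\Ga$ is geometrically irreducible.
\end{stand}

\begin{lemma}\label{Lconst}
Let $L/K$ be a finite extension. Then $F\otimes_KL$ is a field, and any
element of it killed by all the derivations $\{\bar\ga_i,-\}$ lies in $L$.
\end{lemma}

\begin{proof}
By regularity, $F\otimes_KL$ is a field in which $L$ is algebraically
closed. At a generic point of $\g^*$, the $d$ differentials $d\bar\ga_i$
are independent, and the Poisson form has corank $d-N$. So the given
derivations span a space of dimension at least $N$. They are $L$-linear,
and the transcendence degree over $L$ is $N$. Hence they span all
$L$-derivations, and their common kernel is algebraic over $L$.
\end{proof}

\begin{prop}\label{Pmax}
$\Ga$ is its own centralizer in $U$.
\end{prop}

\begin{proof}
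If $u$ commutes with $\Ga$, then $\bar u\in K\cap S(\g)$ by Lemma
\ref{Lconst}. This intersection is $\bar\Ga$ by Theorem \ref{Tfree}.
Subtract an element of $\Ga$ from $u$, and induct on the degree.
\end{proof}

\section{The generic ladder}\label{Sladder}

Suppose that some generators $z_1,\dots,z_e$ among the $\ga_i$ are
ad-nilpotent elements of $\g$, and that there are commuting $h_i\in\g$ with
$[h_i,z_j]=\delta_{ij}z_j$. We allow $e=0$. Let $U^\circ$ and $\Ga^\circ$
be the localizations of $U$ and $\Ga$ at the $z_i$, and let $A$ be the
centralizer of the $z_i$ in $U^\circ$. Thus $A=U$ if $e=0$.

The elements $y_i=h_iz_i^{-1}$ commute, and $[y_i,z_j]=\delta_{ij}$. Lemma
\ref{Ltaylor} in the appendix gives
\begin{equation}\label{Etaylor}
U^\circ=\bigoplus_{\alpha}y^\alpha A,
\end{equation}
and the projection onto $A$ is
$\pi=\sum_\alpha y^\alpha(\ad z)^\alpha/\alpha!$. In particular, $A$ is a
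projective right $\Ga^\circ$-module.

\begin{stand}\label{A4}
There are a vector space $\mf t^*$, a finite group $W\subset GL(\mf t^*)$
and a $W$-stable lattice $\La\subset\mf t^*$ as follows. Put
$R=\C[z_1^{\pm1},\dots,z_e^{\pm1}]\otimes\C[\mf t^*]$, graded by total
degree, and $L=\Frac R$.
\begin{enumerate}
\item $\Ga^\circ$ is identified with $R^W$ as a filtered algebra,
compatibly with the $z_i$.
\item $M=A\otimes_{\Ga^\circ}L$ is the direct sum of the subspaces
$$M_\mu=\{v\in M:\ \ga v=v\cdot\ga(\la+\mu)\ \text{ for all }
\ga\in\Ga^\circ\},\qquad\mu\in\La.$$
\item The $\mu$ with $M_\mu\ne0$ generate $\La$ as a monoid.
\end{enumerate}
\end{stand}

Here $\la$ is the variable point of $\Spec R$, and $W$ and $\La$ act only
on its $\mf t^*$-coordinate.

\begin{prop}\label{Pladder}
Every $M_\mu$, $\mu\in\La$, has dimension one over $L$. Moreover, $M$ is a
simple $A\otimes L$-module.
\end{prop}

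\begin{proof}
Let $\{b_j\}$ be the basis in Theorem \ref{Tfree}. Filter
$\widetilde M=U\otimes_\Ga L\supset M$ by setting
$\deg\sum b_jf_j=\max(\deg b_j+\deg f_j)$. Then
$$\gr\widetilde M=S(\g)\otimes_{\bar\Ga}\gr L,$$
where $\gr L$ is the ring of homogeneous fractions of $R$. This is a
subring of the field $F\otimes_KL$.

The operator $\ad\ga_i$ on $\widetilde M$ is $L$-linear and has degree at
most $\deg\ga_i-1$. It induces the derivation $\{\bar\ga_i,-\}$. On $M_\mu$
it acts by $\ga_i(\la+\mu)-\ga_i(\la)$. So every symbol $\bar v$ of an
element of $M_\mu$ satisfies
\begin{equation}\label{Eeigen}
\{\bar\ga_i,\bar v\}=(\partial_\mu\bar\ga_i)\,\bar v\qquad(1\le i\le d).
\end{equation}
By Lemma \ref{Lconst}, the ratio of two nonzero homogeneous solutions of
\eqref{Eeigen} lies in $\gr L$. Lemma \ref{Lorth} in the appendix now gives
$\dim_LM_\mu\le1$.

The projection $\pi:\widetilde M\to M$ does not raise degrees, and it
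preserves each symbol killed by all $\{\bar z_i,-\}$. Hence $\gr M$ is the
common kernel of these derivations, and so it is a subring. Since
$\pi(\sum b_jf_j)=\sum\pi(b_j)f_j$, it is spanned over $\gr L$ by symbols
of elements of $A$.

The $\bar\ga_i$ form a transcendence basis of $L$, so distinct $\mu$ give
distinct systems of eigenvalues in \eqref{Eeigen}. Therefore symbols from
different $M_\mu$ cannot cancel, and $\gr M=\bigoplus_\mu\gr M_\mu$. This
is a grading of the domain $\gr M$ by $\La$. Its support is a monoid, so
it is all of $\La$.

Finally, a nonzero $A\otimes L$-submodule $M'$ is a sum of some of the
lines $M_\mu$. If it contains $M_\mu$, then
$\gr M'\supset\gr M\cdot\gr M_\mu=\gr M$. So $M'=M$.
\end{proof}

\section{Multiplicities and blocks}

\noindent{\bf Definitions :}
A maximal ideal $\m\subset\Ga$ is {\it nondegenerate} if it contains no
$z_i$. (If $e=0$, there is no condition.) These are the ideals $\m_\la$
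lying under the closed points $\la$ of $\Spec R$, and $\m_\la$ determines
the orbit $W\la$. If $z_i\equiv\zeta_i\bmod\m$, we set
$$V[\m]=\{v\in V(\m):\ z_iv=\zeta_iv\ \text{ for all }i\}.$$
Thus $V[\m]=V(\m)$ when $e=0$.

In general, $V[\m]\neq0$ if and only if $V(\m)\ne0$. By Lemma
\ref{Ltaylor}, the functor $V\mapsto V[\m]$ is exact on Gelfand--Tsetlin
modules on which the $z_i-\zeta_i$ are locally nilpotent.

\begin{theorem}\label{Tmult}
For all closed points $\la,\la'$ of $\Spec R$,
$$\dim Z(\m_\la)[\m_{\la'}]=|W\la'\cap(\la+\La)|.$$
\end{theorem}

\begin{proof}
Write $\m=\m_\la$ and $\m'=\m_{\la'}$. By \eqref{Etaylor},
$Z(\m)=\bigoplus_\alpha y^\alpha(A/A\m)$, and the joint eigenvectors of the
$z_i$ form the summand $A/A\m$. So we need the dimension of $(A/A\m)(\m')$.

Let $\widehat\Ga$ be the completion of $\Ga$ at $\m$, and put
$\widehat A=A\otimes_{\Ga^\circ}\widehat\Ga$. By Theorem \ref{Tfibre},
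$\widehat A$ is a union of finitely generated $\widehat\Ga$-modules that
are stable under the left action of $\Ga^\circ$. A finite commutative
$\widehat\Ga$-algebra is a product of local rings. Hence
$\widehat A=\bigoplus_{\m'}\widehat A(\m')$, where $\widehat A(\m')$
reduces modulo $\m$ to $(A/A\m)(\m')$.

Each summand is projective over the local ring $\widehat\Ga$, hence free
by Kaplansky's theorem. So the dimension we want is its rank. To compute
the rank, extend scalars to the fraction field of the completion
$\widehat R$ of $R$ at $\la$. Then $\widehat A$ becomes the direct sum of
the lines $M_\mu$. On $M_\mu$, the algebra $\Ga^\circ$ acts through the
homomorphism to $\widehat R$ given by translation by $\mu$. This line
belongs to the summand indexed by $\m'$ exactly when $\m_{\la+\mu}=\m'$,
that is, when $\la+\mu\in W\la'$.
\end{proof}

\begin{cor}\label{Cbound}
If $V_1,\dots,V_s$ are the distinct simple Gelfand--Tsetlin modules in
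which $\m_\la$ occurs, then
$1\le\sum_j\dim V_j[\m_\la]\le|W\la\cap(\la+\La)|$.
\end{cor}

\begin{proof}
$Z(\m_\la)$ maps onto $\bigoplus_jV_j$. Now use exactness.
\end{proof}

\noindent{\bf Definition :}
The {\it block} $\mathcal G(\la)$ consists of the finitely generated
Gelfand--Tsetlin modules in which only the ideals $\m_{\la+\mu}$,
$\mu\in\La$, occur. (We do not require blocks to be indecomposable.)

\begin{theorem}\label{Tblock}\hfill
\begin{enumerate}
\item The category of finitely generated Gelfand--Tsetlin modules in which
only nondegenerate ideals occur is the direct sum of the distinct blocks.
\item For $\mu\in\La$, the modules $Z(\m_\la)$ and $Z(\m_{\la+\mu})$ have
the same composition factors, with the same multiplicities.
\item The simple objects of $\mathcal G(\la)$ are the composition factors
of the single module $Z(\m_\la)$. There are at most $c$ of them.
\end{enumerate}
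\end{theorem}

\begin{proof}
(1) A vector in $V(\m_\la)$ generates a module that is filtered by
quotients of $Z(\m_\la)$. By Theorem \ref{Tmult}, this module lies in
$\mathcal G(\la)$. So the sum of the weight spaces of $V$ over one orbit of
$W\ltimes\La$ is a submodule.

(2) Put $P=U\otimes_\Ga R$. Define $P'$ in the same way, with
$\Ga\to R$ followed by translation by $\mu$. Both are free over $R$. Their
fibres at the point $\la$ are $Z(\m_\la)$ and $Z(\m_{\la+\mu})$.

A nonzero vector of $M_\mu\cap P$ defines a $U\otimes R$-linear map
$\varphi:P'\to P$, sending $1$ to that vector. Similarly, $M_{-\mu}$ gives
a map $\varphi':P\to P'$. After tensoring with $L$, these restrict to
nonzero maps between the simple module $M$ and its translate. Since
$M_0\cap P=R\cdot1$, it follows that $\varphi\varphi'=f$ and
$\varphi'\varphi=f'$ for some nonzero $f,f'\in R$.

Choose a line through $\la$ on which $ff'$ does not vanish identically. Let
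$O$ be its local ring at $\la$, with uniformizer $s$. Then
$\varphi:P'\otimes_RO\to P\otimes_RO$ is injective, and its cokernel $Q$ is
killed by a power of $s$. By Theorem \ref{Tfree}, $Q$ has finite length
over $U$. The snake lemma gives an exact sequence
$$0\to\ker(s|_Q)\to Z(\m_{\la+\mu})\to Z(\m_\la)\to Q/sQ\to0.$$
The two outer terms have the same class in the Grothendieck group, because
$Q$ has finite length. Hence so do the two inner terms. (This is the
Brauer--Nesbitt argument.)

(3) Each simple object is a quotient of some $Z(\m_{\la+\mu})$. Now apply
(2).
\end{proof}

\section*{\bf Part 2 : The orthogonal and symplectic chains}

\section{The chains, and the oscillator algebra}\label{Schains}

For $\g=\mf{so}(n)$, $n\ge3$, we take the standard chain
$\g_k=\mf{so}(k)$, $2\le k\le\ell=n$.

For $\g=\mf{sp}(2n)$, choose the positive roots given by
$\eta_1>\dots>\eta_n>0$, and let $z_i$ be a root vector for $2\eta_i$. Let
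$\mf{sp}(2m)$ be the standard subalgebra on the indices $1,\dots,m$. Let
$V_m$ and $V_m^-$ be the spans of the root vectors for
$\eta_{m+1}\pm\eta_i$ and $-\eta_{m+1}\pm\eta_i$ respectively, where
$i\le m$. Then $\mf h_m=V_m\oplus\C z_{m+1}$ is a Heisenberg algebra, and
$\mf j_m=\mf{sp}(2m)\ltimes\mf h_m$ is the symplectic oscillator algebra.
Our chain is
$$\mf j_0\subset\mf{sp}(2)\subset\mf j_1\subset\mf{sp}(4)\subset\dots
\subset\mf j_{n-1}\subset\mf{sp}(2n),$$
so that $\g_{2m}=\mf{sp}(2m)$, $\g_{2m+1}=\mf j_m$ and $\ell=2n$. (These
intermediate algebras appear in \cite{Sh}.)

In both cases, $\mf Z_k$ is the center of $U(\g_k)$, and $\Ga$ is generated
by all the $\mf Z_k$. We call $k$ a {\it row}.

Fix $m$ and write $z=z_{m+1}$. The algebra $\mathcal W=U(\mf h_m)[z^{-1}]$
is a Weyl algebra over $\C[z^{\pm1}]$. The Weil representation
(cf. \cite{Kh}) is a Lie algebra map $q:\mf{sp}(2m)\to\mathcal W$, quadratic
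in $V_m$, such that $x'=x-q(x)$ commutes with $\mathcal W$. The $x'$ span a
copy $\mf{sp}(2m)'$ of $\mf{sp}(2m)$, and
\begin{equation}\label{Eweil}
U(\mf j_m)[z^{-1}]=U(\mf{sp}(2m)')\otimes\mathcal W.
\end{equation}

Write the points of $\mf j_m^*$ as $(x,v,\zeta)$, with $x\in\mf{sp}(2m)$,
$v\in\C^{2m}$ and $\zeta\in\C$. Let $\omega$ be the symplectic form. With a
suitable scaling of $v$, the symbols of the $x'$ are the coordinates of the
matrix $x-\zeta^{-1}\omega(v,-)v$. Its characteristic polynomial,
multiplied by $\zeta$, is
\begin{equation}\label{Echar}
\det(t-x)\bigl(\zeta+\omega(v,(t-x)^{-1}v)\bigr)
=\zeta t^{2m}+\sum_{i=1}^mc_it^{2m-2i}.
\end{equation}

\begin{lemma}[cf. \cite{PPY}]\label{Lcenter}
$\gr\mf Z_{2m+1}=\C[\zeta,c_1,\dots,c_m]$.
\end{lemma}

\begin{proof}
By symmetrization, the left side is $S(\mf j_m)^{\mf j_m}$. The Poisson
version of \eqref{Eweil} gives the claim after inverting $\zeta$. The $c_i$
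remain algebraically independent on $\zeta=0$, as one sees by taking $x$
diagonal. So a polynomial in $\zeta$ and the $c_i$ that is divisible by
$\zeta$ in $S(\mf j_m)$ is already divisible by $\zeta$ in
$\C[\zeta,c_1,\dots,c_m]$.
\end{proof}

Choose generators of each $\mf Z_k$ that lift homogeneous free generators
of $\gr\mf Z_k$, including $z_{m+1}$ in the row $2m+1$ of the symplectic
chain. Their total number is $\sum_{k=2}^n\lfloor k/2\rfloor$ for
$\mf{so}(n)$, and $n(n+1)$ for $\mf{sp}(2n)$. In both cases this is
$\dim\g-N$. So we are in the Setup of Part 1.

\section{The zero fibre}

Let $G_k$ be the connected subgroup with Lie algebra $\g_k$. If $\g_k$ is
reductive, let $B_k$ be a Borel subgroup of $G_k$, taken to be the standard
one in the symplectic case. If $\g_k=\mf j_m$, let $B_k$ be the connected
subgroup with Lie algebra
$$\mf b_{2m+1}=\mf b_{2m}\oplus V_m^+\oplus\C z_{m+1},$$
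where $V_m^+$ is the Lagrangian subspace spanned by the root vectors for
$\eta_i+\eta_{m+1}$, $i\le m$. Put $\B_k=G_k/B_k$, with moment map
$\Phi_k:T^*\B_k\to\g_k^*$. For the first row, $\B_k$ is a point.

\begin{lemma}\label{Lsph}\hfill
\begin{enumerate}
\item $G_k$ has finitely many orbits on $\B_{k+1}\times\B_k$.
\item If $X\in\N$, then $X|_{\g_k}$ lies in the image of $\Phi_k$ for all
$k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We must show that $B_k$ has finitely many orbits on $\B_{k+1}$. When
$G_{k+1}$ is reductive, it suffices to find an open orbit, by \cite{Br,Vi}.
In the orthogonal case, an open orbit exists because the branching is
multiplicity-free \cite{VK}.

Next, let $\g_k=\mf j_m$, and let $T$ be the diagonal torus of $Sp(2m)$.
Then $\mf b_k$ is spanned by the Lie algebra of $T$ and all positive root
vectors of $\mf{sp}(2m+2)$, except those for $\eta_i-\eta_{m+1}$. So the
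orbits of $B_k$ on the open Bruhat cell correspond to the orbits of $T$ on
the product of the omitted root subgroups. The weights $\eta_1,\dots,\eta_m$
of this action are independent, so there is an open orbit.

Finally, let $\g_{k+1}=\mf j_m$. Then $\B_{k+1}$ is the vector bundle
$Sp(2m)\times_{B_k}(V_m/V_m^+)$. Each $B_k$-orbit on the base contains a
$T$-fixed point. The torus acts on the fibre there with independent
weights, hence with finitely many orbits.

(2) The image of $\Phi_k$ is $G_k\cdot\mf b_k^\perp$. For reductive $\g_k$
this is the zero set of the invariants of positive degree, as required.

For $\g_k=\mf j_m$, write $X|_{\g_k}=(x,v,\zeta)$. Then $\zeta=0$, and $x$
is nilpotent because the invariants of the previous row vanish. By
\eqref{Echar}, $\omega(v,x^iv)=0$ for all $i$. So the vectors $x^iv$ span
an $x$-stable isotropic subspace. Extend it to an $x$-stable Lagrangian
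subspace, and choose an $x$-stable full flag in the latter. An element of
$Sp(2m)$ that makes this flag standard moves $(x,v,0)$ into
$\mf b_k^\perp$.
\end{proof}

Conormal varieties were used to bound such fibres by Colarusso and Evens
\cite{CE1,CE2}. We apply their idea to all steps of the chain at once.

\begin{prop}\label{Pzero}
Standing Assumption \ref{A1} holds.
\end{prop}

\begin{proof}
Let $Y\subset\prod_kT^*\B_k$ be the set of tuples $(p_k,\xi_k)_k$ with
$\Phi_{k+1}(\xi_{k+1})|_{\g_k}=\Phi_k(\xi_k)$ for all $k<\ell$. This
equation says that $(\xi_{k+1},-\xi_k)$ is conormal to the $G_k$-orbit of
$(p_{k+1},p_k)$.

By Lemma \ref{Lsph}(1), $Y$ is a finite union of smooth irreducible locally
closed subsets $Y'$, on each of which every pair $(p_{k+1},p_k)$ stays in a
single orbit. Let $\theta_k$ be the Liouville form of $T^*\B_k$. The
conormal condition gives $\theta_{k+1}=\theta_k$ on $Y'$. The form of the
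first row is zero, so $\theta_\ell=0$ on $Y'$.

By generic smoothness, the image of $Y'$ in $T^*\B$ is isotropic, and so
has dimension at most $N$. By Lemma \ref{Lsph}(2), these images cover
$\Phi^{-1}(\N)$.
\end{proof}

\section{The generic fibre}

\begin{prop}\label{Pgeneric}
Standing Assumption \ref{A3} holds.
\end{prop}

\begin{proof}
We first show that the map
\begin{equation}\label{Estep}
\g_{k+1}^*\longrightarrow\g_k^*\times\Spec\gr\mf Z_{k+1}
\end{equation}
is dominant, with geometrically irreducible generic fibre. We may work
over an algebraically closed extension field, and move the generic point of
$\g_k^*$ by $G_k$. Thus the matrix $x$ below is diagonal, with distinct
nonzero eigenvalues $\pm x_i$, and one zero eigenvalue if its size is odd.
We write $v_{\pm i}$ and $v_0$ for coordinates in an eigenbasis.

\smallskip\noindent$\bullet$ $\mf{so}(k)\subset\mf{so}(k+1)$. A point over
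$x$ is given by a vector $v$, and has characteristic polynomial
$\det(t-x)\bigl(t+(v,(t-x)^{-1}v)\bigr)$. By partial fractions, fixing the
invariants means fixing the products $v_iv_{-i}$. When $k$ is odd it also
fixes $v_0$, since the Pfaffian is a nonzero multiple of $v_0\prod x_i$.

\smallskip\noindent$\bullet$ $\mf{sp}(2m)\subset\mf j_m$. By \eqref{Echar},
fixing the invariants means fixing $\zeta$ and the products $v_iv_{-i}$.

\smallskip\noindent$\bullet$ $\mf j_m\subset\mf{sp}(2m+2)$. Since
$\zeta\ne0$, the Heisenberg group moves the point of $\mf j_m^*$ to the
form $(x,0,\zeta)$. The remaining coordinates are a vector $w\in\C^{2m}$
and two entries $a,b$ of the last $2\times2$ block. With suitable scalings,
the Schur complement formula gives the characteristic polynomial
$$\det(t-x)\bigl(t^2-a^2-\zeta b-\zeta\,\omega(w,(t-x)^{-1}w)\bigr).$$
So fixing the invariants means fixing $a^2+\zeta b$ and the products
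$w_iw_{-i}$.

\smallskip
In each case, the fixed quantities take arbitrary values. The generic fibre
is a product of hyperbolas, times a line in the last case. This proves the
claim about \eqref{Estep}.

Now let $F_k=\C(\g_k^*)$, and let $K_k$ be the subfield generated by the
invariants of the rows up to $k$. For the first row, $F_k=K_k$. Let
$\mathbf c$ denote the generating invariants of the row $k+1$; they are
algebraically independent over $F_k$. If $F_k/K_k$ is regular, then so is
$F_k(\mathbf c)/K_{k+1}$. We just showed that $F_{k+1}/F_k(\mathbf c)$ is
regular. Hence so is $F_{k+1}/K_{k+1}$.
\end{proof}

\section{Shift operators}\label{Sshift}

\begin{prop}\label{Palg}
Standing Assumption \ref{A2} holds.
\end{prop}

\begin{proof}
The principal anti-automorphism of $U$ preserves each $\mf Z_k$, so one
side suffices. Let $\ga\in\mf Z_k$. Any $u\in U$ lies in a
finite-dimensional $\ad\g_k$-stable subspace $E$, and $E\cdot U(\g_k)$ is a
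quotient of the bimodule $E\otimes U(\g_k)$. If $\g_k$ is reductive, Lemma
\ref{Lkostant} in the appendix gives the required relation.

Let $\g_k=\mf j_m$ and $z=z_{m+1}$. The ideal $\mf h_m$ acts nilpotently on
$E$, hence trivially on each composition factor $E_0$. By \eqref{Eweil},
$$E_0\otimes U(\mf j_m)[z^{-1}]
=\bigl(E_0\otimes U(\mf{sp}(2m)')\bigr)\otimes\mathcal W$$
as bimodules, and $\ga$ is a Laurent polynomial in $z$ over the center of
$U(\mf{sp}(2m)')$. So Lemma \ref{Lkostant} gives a relation on each factor.
Multiply these relations and clear the denominators.
\end{proof}

We now specify the data of Section \ref{Sladder}. In the orthogonal case
$e=0$. In the symplectic case we take $z_1,\dots,z_n$, and $h_i$ is half
the coroot of $2\eta_i$.

Put $\mf s_k=\g_k$ if $\g_k$ is reductive, and $\mf s_k=\mf{sp}(2m)'$ if
$\g_k=\mf j_m$. Let $W_k$ be its Weyl group, acting on
$\mf t_k^*=\C^{r_k}$, where $r_k=\lfloor k/2\rfloor$. We use the standard
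coordinates, in which the nonzero weights of the vector representation are
the unit vectors $\pm e_{k,i}$. Set
$$\mf t^*=\bigoplus_k\mf t_k^*,\qquad W=\prod_kW_k,\qquad
\La=\bigoplus_{k<\ell}\Z^{r_k}.$$

\begin{prop}\label{Pshift}
Standing Assumption \ref{A4} holds.
\end{prop}

\begin{proof}
(1) By \eqref{Eweil}, $\Ga^\circ$ is generated by the $z_i^{\pm1}$ and the
centers of the $U(\mf s_k)$. Their generators have algebraically
independent symbols, by Theorem \ref{Tfree}. So the $\rho$-shifted
Harish-Chandra isomorphisms identify $\Ga^\circ$ with $R^W$ as a filtered
algebra.

(2) The space $M$ is spanned by elements $u\in U$ that commute with all the
$z_i$. We claim that such an element lies in a finite-dimensional
semisimple $\ad\mf s_k$-module with weights in $\Z^{r_k}$. For reductive
$\g_k$ this is clear.

For $\g_k=\mf j_m$, let $D$ be the centralizer of $z=z_{m+1}$ in
$U[z^{-1}]$. By Lemma \ref{Ltaylor}, $D=\mathcal W\otimes_{\C[z^{\pm1}]}C$,
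where $C$ is the centralizer of $\mf h_m$. Now $\ad x'$ vanishes on
$\mathcal W$, and equals $\ad x$ on $C$. This proves the claim.

By Lemma \ref{Lkostant}, the center of $U(\mf s_k)$ acts diagonalizably on
$M$, with shifts in $\Z^{r_k}$. The top row and the $z_i$ are central in
$A$. All these actions commute, so (2) follows.

(3) Fix a row $k<\ell$ with $r_k>0$. We find an $\ad\mf s_k$-stable copy
$V$ of the vector representation such that:
\begin{enumerate}
\item[(a)] $V$ commutes with $\mf Z_j$ for all $j>k$;
\item[(b)] multiplication is injective on $V\otimes U(\mf s_k)$;
\item[(c)] $V\cap A$ generates $V$ under $\ad\mf s_k$.
\end{enumerate}

In the orthogonal case, take the complement of $\g_k$ in $\g_{k+1}$. For
$\g_k=\mf{sp}(2m)$, take $V_m$; its highest weight vector commutes with all
the $z_i$. In both cases (b) follows from the PBW theorem.

For $\g_k=\mf j_m$, put $z=z_{m+1}$ and
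$P=U(\mf j_m\oplus\C h_{m+1})[z^{-1}]$. Then $\ad\mf h_m$ maps $V_m^-+P$
into $P$. Apply the projections of Lemma \ref{Ltaylor}, first for the pair
$(y_{m+1},z)$ and then for the generators of $\mathcal W$. They send each
$v\in V_m^-$ to an element of $C\cap(v+P)$. Thus
$$C\cap(V_m^-+P)\longrightarrow V_m^-$$
is a surjection of locally finite $\ad\mf{sp}(2m)$-modules. Let $V$ be the
image of a splitting. It is a module for $\ad\mf s_k$, since $\ad x'=\ad x$
on $C$. It lies in $U(\g_{k+1})[z^{-1}]$, which gives (a). The PBW theorem
gives (b), because $U(\mf s_k)\subset P$. Its highest weight vector
commutes with all the $z_i$, which gives (c). (Localizations of this kind
are also studied in \cite{Pe}.)

Now consider the projection of Lemma \ref{Lkostant} for $E=V$ and the
weight $\pm e_{k,i}$. It is nonzero, right $U(\mf s_k)$-linear, and commutes
with $\ad\mf s_k$. By (c), it does not vanish on $V\cap A$. By (b) and the
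flatness of $U$ over $\Ga$, the resulting vector is nonzero in $M$. By (a),
it has no shift in the rows above $k$. So $M_\mu\ne0$ for some
$$\mu\in\pm e_{k,i}+\bigoplus_{j<k}\Z^{r_j},$$
for each sign and each $i$. By induction on $k$, these $\mu$ generate $\La$
as a monoid.
\end{proof}

\section{The main theorem}

All four assumptions have now been verified. Theorems
\ref{Tfree}--\ref{Tblock}, Proposition \ref{Pmax} and Corollary
\ref{Cbound} give the following.

\begin{theorem}\label{main}
Let $\g=\mf{so}(n)$, $n\ge3$, or $\g=\mf{sp}(2n)$. Let $\Ga$ be as in
Section \ref{Schains}, and let $W$ and $\La$ be as in Section
\ref{Sshift}. There is a constant $c=c(\g)$ such that the following hold.
\begin{enumerate}
\item $\Ga$ is a polynomial algebra, and a maximal commutative
Harish-Chandra subalgebra of $U(\g)$. Moreover, $U(\g)$ is free as a left
and as a right $\Ga$-module.
\item Finitely generated Gelfand--Tsetlin modules have finite length.
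Every maximal ideal of $\Ga$ occurs in at least one, and at most $c$,
simple Gelfand--Tsetlin modules.
\end{enumerate}
Now let $\m_\la$ be any maximal ideal if $\g=\mf{so}(n)$, and any
nondegenerate one if $\g=\mf{sp}(2n)$.
\begin{enumerate}
\item[(3)] $\dim Z(\m_\la)[\m_{\la'}]=|W\la'\cap(\la+\La)|$ for all $\la'$.
\item[(4)] The sum of $\dim V[\m_\la]$ over all simple Gelfand--Tsetlin
modules $V$ is at most $|W\la\cap(\la+\La)|$. This in turn is at most
$$\prod_{k=2}^{n-1}|W(\mf{so}(k))|\quad\text{for }\mf{so}(n),\qquad
\prod_{m=1}^{n-1}(2^m\,m!)^2\quad\text{for }\mf{sp}(2n).$$
\item[(5)] The block $\mathcal G(\la)$ has at most $c$ simple objects, and
all of them are composition factors of $Z(\m_\la)$.
\end{enumerate}
\end{theorem}

For the numerical bounds in (4), note that points of $\la+\La$ agree with
$\la$ in the top row.

\begin{remark}
If $W\la\cap(\la+\La)=\{\la\}$, then $\m_\la$ occurs in exactly one simple
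module $V$, and $\dim V[\m_\la]=1$. At the other extreme, let each row of
$\la$ below the top be regular with integer entries. Then
$\dim Z(\m_\la)[\m_\la]$ equals the product in (4). For $\mf{so}(4)$ it is
$2$, and for $\mf{sp}(4)$ it is $4$.
\end{remark}

\begin{remark}
We do not parametrize the simple objects of a block, as \cite{KTWWY,We} do
for $\mf{gl}(n)$. Nor do we show that a simple module attains the bound in
(4). For the degenerate characters of $\mf{sp}(2n)$, we have proved (1) and
(2), but no analogue of (3)--(5).
\end{remark}

\appendix
\section{Algebraic preliminaries}

The three facts below are standard. The first is Taylor's formula
(cf. \cite[\S4.7]{Dix}).

\begin{lemma}\label{Ltaylor}
Let $y,z$ be elements of a $\C$-algebra $D$, with $[y,z]=1$.
\begin{enumerate}
\item If $\ad z$ is locally nilpotent, then $D=\bigoplus_ay^aD^z$, where
$D^z$ is the centralizer of $z$. The projection onto $D^z$ is
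$\sum_ay^a(\ad z)^a/a!$.
\item If $\ad y$ is also locally nilpotent, then $D$ is the tensor product
of the Weyl algebra generated by $y,z$ and its centralizer.
\item If $z-\zeta$ acts locally nilpotently on a $D$-module $V$, then
$V=\bigoplus_ay^a\ker(z-\zeta)$.
\end{enumerate}
\end{lemma}

\begin{lemma}[\cite{Ko,BG}]\label{Lkostant}
Let $\mf s$ be reductive. Identify the center $\mf Z$ of $U(\mf s)$ with
the Weyl group invariants in $\C[\mf t^*]$, by the $\rho$-shifted
Harish-Chandra map. Let $E$ be a finite-dimensional semisimple module, and
make $E\otimes U(\mf s)$ a bimodule by the diagonal left action and right
multiplication. Then
$$(E\otimes U(\mf s))\otimes_{\mf Z}\C(\mf t^*)$$
is a direct sum of nonzero subspaces indexed by the distinct weights $\mu$
of $E$. On the one indexed by $\mu$, each $\ga\in\mf Z$ acts from the left
by $\ga(\la+\mu)$.

In particular, left multiplication by $\ga$ on $E\otimes U(\mf s)$
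satisfies a monic equation with coefficients in $\mf Z$, acting on the
right.
\end{lemma}

\begin{proof}
The Verma module of generic highest weight is faithful for
$U(\mf s)\otimes_{\mf Z}\C(\mf t^*)$. Its tensor product with $E$ is a
direct sum of Verma modules, with highest weights shifted by the weights of
$E$. This gives the decomposition. The polynomial
$\prod_\mu(t-\ga(\la+\mu))$ has invariant coefficients, and $U(\mf s)$ is
free over $\mf Z$. This gives the last claim.
\end{proof}

\begin{lemma}\label{Lorth}
Let $L$ be a field of rational functions, with its degree filtration.
Suppose that an $L$-vector space has a basis $\{b_j\}$ with
$\deg\sum b_jf_j=\max(\deg b_j+\deg f_j)$. Then every finite-dimensional
subspace $E$ has a basis whose symbols are independent over $\gr L$.
\end{lemma}

\begin{proof}
Take $0\ne v\in E$, and an index $j$ at which its degree is attained. The
vectors of $E$ with zero $j$-th coordinate form a hyperplane, which has
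such a basis by induction. The symbols of that basis have zero $j$-th
coordinate, whereas $\bar v$ does not.
\end{proof}

\end{document}
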